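\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\title{The most singular hyperplane sections of a general hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine asymptotically the largest Milnor and Tjurina numbers of a hyperplane section of a general complex hypersurface of dimension $n$ and any degree $d\geq3$. The largest Milnor number is $(1+o(1))2^\kappa$, where $\kappa$ is maximal with $\kappa(\kappa+1)/2\leq n$. We prove the same formulas for critical points in generic families of functions, and deduce a sharp bound for the modality of a critical point of large Milnor number.
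\end{abstract}

\maketitle

\section{Introduction}
The singular hyperplane sections of a smooth hypersurface $X\subset\bP^{n+1}$ determine the local structure of its dual variety. When $X$ is general and $n$ is small they are well understood: they were studied by Bruce \cite{Bruce} and enumerated by Kazarian \cite{Kaz}. Laza--Sacc\`a--Voisin showed that on a general cubic fourfold their total Tjurina number is at most $5$ \cite[Lemma 3.8]{LSV}, a step in the compactification of the intermediate Jacobian fibration. This bound is $n+1$, the number of parameters of a hyperplane. From $n=6$ on, singularities with moduli appear, and counting parameters no longer says how singular a section can be.

Little seems to be known in large dimension. Dimca--Ilardi proved that some section has total Milnor number at least $n+1$ \cite{DI}. In the other direction, Teissier's work on equisingular families \cite{Tei}, combined with Lech's inequality \cite{Lech}, leads to an upper bound of the form $\exp(O(\sqrt n\log n))$, and we know of no better one. More is known for two neighbouring problems. In the Gabrielov--Khovanskii problem one asks for the largest multiplicity of a solution of $n$ equations that occurs in codimension $n$, and Pukhlikov placed it between $2^{\lfloor\sqrt n\rfloor}$ and $\exp(O(\sqrt n))$ \cite{Puk12,Puk16}. For fibres of general projections of $n$-folds, lower bounds of size roughly $2^{\sqrt n}$ are due to Lazarsfeld \cite[Proposition 7.2.17]{Laz} and Beheshti--Eisenbud \cite{BE}, and upper bounds were given by Ran \cite{Ran}. These results concern generic maps, and do not apply to gradients.

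In this paper we find the exact asymptotics. Let $\mu(n,d)$ and $\tau(n,d)$ be the largest total Milnor and Tjurina numbers of a hyperplane section of a general hypersurface of degree $d$ in $\bP^{n+1}$. Put
\[
\kappa(n):=\max\Big\{b:\binom{b+1}2\leq n\Big\}\sim\sqrt{2n},\qquad
\sigma(b):=\max_j\sum_{i=j-3}^{j}\binom bi\sim 2^{b+2}\sqrt{\frac2{\pi b}} .
\]

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is an $n_0$ such that, for all $n\geq n_0$ and $d\geq3$, and with $\kappa=\kappa(n)$,
\[
2^\kappa\leq\mu(n,d)\leq(1+\varepsilon)2^\kappa,\qquad
\sigma(\kappa)\leq\tau(n,d)\leq(1+\varepsilon)\sigma(\kappa).
\]
\end{theorem}

The lower bounds are elementary and hold for every smooth hypersurface (Proposition \ref{lower}). The content of the theorem is that nothing appreciably worse occurs. The multiplicity of the dual variety at a hyperplane $H$ is the total Milnor number of $X\cap H$ \cite{Dim}, so we obtain:

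\begin{corollary}
The dual of any smooth hypersurface of degree $d\geq3$ in $\bP^{n+1}$ has a point of multiplicity at least $2^{\kappa(n)}$. For a general hypersurface, the largest multiplicity is $(1+o(1))2^{\kappa(n)}$ as $n\to\infty$, uniformly in $d$.
\end{corollary}

The number $2^\kappa$ is the Milnor number of the cone over a smooth cubic in $\kappa$ variables. The expectation that such cones are essentially the worst critical points in generic families with many parameters goes back to Arnold, who expressed it in terms of the singularity index \cite{Arn}. We confirm it for the Milnor number. Let $\calP_{N,d}$ be the space of polynomials of degree at most $d$ in $N$ variables with no constant or linear terms. The critical points met in generic $a$-parameter families of functions are those occurring in codimension at most $a$ in these spaces.

\begin{theorem}\label{main2}
For every $\varepsilon>0$ there is an $a_0$ with the following property. Let $a\geq a_0$, $d\geq a+2$ and $N\geq1$, and let $B\subset\calP_{N,d}$ be an irreducible subvariety of codimension at most $a$. Then a general $f\in B$ satisfies
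\[
\mu(f)\leq(1+\varepsilon)2^{\kappa(a)},\qquad\tau(f)\leq(1+\varepsilon)\sigma(\kappa(a)).
\]
If $N\geq\kappa(a)$, there is such a $B$ on which $\mu\geq2^{\kappa(a)}$ and $\tau\geq\sigma(\kappa(a))$.
\end{theorem}

This has a consequence for individual singularities, in which there is no error term.

\begin{corollary}\label{modality}
Let $f$ be an isolated critical point in any number of variables, with sufficiently large Milnor number $\mu$, and let $k=\lfloor\log_2\mu\rfloor$. Then the right modality of $f$ is at most
\[
\mu-1-\binom{k+1}2 .
\]
Equality holds for $x_1^3+\dots+x_k^3$.
\end{corollary}

\subsection*{Outline}
Section \ref{sec: prelim} fixes notation and proves the lower bounds. For the upper bounds, the difficulty is that the cubic part of a singularity can itself be singular, even along a locus of positive dimension. In Section \ref{sec: cubics} we show that this has a negligible effect in small codimension. The main step is a lower bound for the degree of the gradient map of a cubic form (Proposition \ref{polar}). In Section \ref{sec: main} we treat Tjurina numbers and deduce the results above.

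\section{Preliminaries}\label{sec: prelim}

We work over $\bC$, and write $(\calO,\fm)$ for the ring of convergent power series in the variables under consideration. A very general point of a variety is one outside a countable union of proper closed subsets. The empty set has infinite codimension.

\begin{definition}
Let $f\in\fm^2$, and let $J_f$ be the ideal generated by its partial derivatives. The \emph{Milnor} and \emph{Tjurina numbers} of $f$ are $\mu(f)=\dim\calO/J_f$ and $\tau(f)=\dim\calO/(f,J_f)$. The \emph{corank} of $f$ is that of its quadratic part.
\end{definition}

These numbers depend only on the hypersurface germ defined by $f$. A hyperplane section $Y$ of a smooth hypersurface $X$ of degree $d\geq3$ has isolated singularities, and summing over them gives the \emph{total} numbers $\mu(Y)$ and $\tau(Y)$. Their maxima over all $Y$ are upper semicontinuous in $X$. We may therefore compute $\mu(n,d)$ and $\tau(n,d)$ on a very general $X$.

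Suppose that $f$ has corank $b$. After a linear change of coordinates we can write
\begin{equation}\label{normal form}
f=\sum_{i=1}^pu_i^2+F(z)+\sum_{i=1}^pu_iQ_i(z)+R(z)+\cdots,\qquad z=(z_1,\dots,z_b).
\end{equation}
Here $Q_i,F,R$ are forms of degrees $2,3,4$, and the omitted terms have weight at least $5$ when $z_j$ has weight $1$ and $u_i$ has weight $2$. By the splitting lemma, $f$ is right equivalent to $\sum u_i^2+g(z)$, where
\begin{equation}\label{residual}
g\equiv F+G \bmod\fm^5,\qquad G=R-\tfrac14\sum Q_i^2 .
\end{equation}
We call $g$ the \emph{residual germ}. It has the same Milnor and Tjurina numbers as $f$.

\begin{definition}
An ideal $J\subset\calO$ has \emph{exponent at most $L$} if $\ord J(\gamma)\leq L\ord\gamma$ for every nonconstant holomorphic arc $\gamma$ with $\gamma(0)=0$. Here $\ord J(\gamma)$ is the least order of vanishing of an element of $J$ along $\gamma$.
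\end{definition}

For an integer $L$, this means that $\fm^L$ lies in the integral closure of $J$. In $b$ variables the Brian\c{c}on--Skoda theorem \cite{BS} then gives $\fm^{bL}\subset J$. By the chain rule, $J_f$ and $(f,J_f)$ have the same order along every such arc, so the condition on $J_f$ depends only on the hypersurface germ. If it holds for $J_f$, it holds for the Jacobian ideal of the residual germ.

We can now prove the lower bounds. The argument for $\tau$ follows \cite[Proposition 2.2]{BE}.

\begin{proposition}\label{lower}
A germ of corank $b$ has $\mu\geq2^b$ and $\tau\geq\sigma(b)$. Every smooth hypersurface $X\subset\bP^{n+1}$ of degree $d\geq3$ has a hyperplane section with a point of corank at least $\kappa(n)$.
\end{proposition}
\begin{proof}
By semicontinuity we may assume that the cubic part of the residual germ $g$ is smooth. The associated graded ring of $A=\calO/J_g$ is then a complete intersection of $b$ quadrics, with Hilbert function $\binom bi$. Thus $\mu=2^b$. By Euler's formula the class of $g$ lies in $\fm^4A$. Multiplication by $g$ therefore maps $A/\fm^{j-3}A$ to $A/\fm^{j+1}A$, with cokernel of dimension at least $\sum_{i=j-3}^j\binom bi$. Hence $\tau\geq\sigma(b)$.

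At a point of $X$, write its equation as $\Phi=x_0^{d-1}x_{n+1}+x_0^{d-2}Q(x_1,\dots,x_{n+1})+\cdots$. One sees that the corank of the tangent hyperplane section equals the corank of the Hessian matrix of $\Phi$. Symmetric matrices of corank at least $\kappa=\kappa(n)$ form a cone of codimension $\binom{\kappa+1}2\leq n$. Its preimage in the affine cone over $X$ contains the vertex, since $d\geq3$. The preimage therefore has dimension at least $1$.
\end{proof}

We will use two further standard facts. The first is that multiplication by a power of $\sum z_i$ has maximal rank in each degree of $\bC[z]/(z_1^2,\dots,z_b^2)$, by the hard Lefschetz theorem for $(\bP^1)^b$ \cite{Sta}. Consequently
\begin{equation}\label{Lefschetz}
\dim\bC[z]/\big(z_1^2,\dots,z_b^2,(z_1+\dots+z_b)^4\big)=\sigma(b).
\end{equation}

The second concerns generic initial ideals \cite[Sections 15.8 and 15.9]{Eis}. Let $W$ be a vector space of forms of one degree. Take general coordinates $z_1>\dots>z_b$, and the lexicographic or reverse lexicographic order. The span $W_0$ of the leading monomials of $W$ has the same dimension as $W$, and is a limit of images of $W$ under diagonal matrices. By Galligo's theorem it is \emph{strongly stable}: if a monomial is missing from $W_0$, then so is any monomial obtained from it by replacing variables with variables of larger index.

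\section{Cubic forms in small codimension}\label{sec: cubics}

Let $V=\bC^b$ with $b\geq1$, and let $S_j=\Sym^jV^*$. We say that an ideal $J\subset\fm^2$ is \emph{modelled on} $F\in S_3$ if its image in $\fm^2/\fm^3$ is spanned by the partial derivatives of $F$. The main example is $J_g$ for $g$ as in \eqref{residual}. This section is devoted to the following estimates.

\begin{theorem}\label{colength}
Let $J$ be an ideal modelled on $F\in S_3$, of exponent at most $L$.
\begin{enumerate}
\item For each $m\geq0$, if $F$ lies outside a certain closed subset of $S_3$ of codimension greater than $m$, then
\[
\dim\calO/J\leq2^bL^{s},\qquad s=\min\{b,\,8+5\sqrt{m/b}\}.
\]
\item Let $b$ be sufficiently large and $L\leq b^4$. If $F$ lies outside a certain closed subset of $S_3$ of codimension greater than $b^{9/8}$, then
\[
\dim\calO/J\leq\big(1+e^{-b^{1/3}}\big)2^b.
\]
\end{enumerate}
The closed subsets do not depend on $J$ or $L$.
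\end{theorem}

The proof uses two invariants of $F$. The first is the dimension $s(F)$ of the affine cone $\{\nabla F=0\}$. For the second, let $W\subset S_2$ be a subspace and $0\leq j<b$. Let $\delta_j(W)$ be the number of points, away from the base locus of $W$, in which $j$ general members of $W$ meet a general $\bP^j\subset\bP(V)$. These intersections are transverse by Bertini's theorem. In a general $\bP^{j+1}$ the same members cut out, away from the base locus, a curve of degree $\delta_j$. Thus $\delta_{j+1}\leq2\delta_j$. Taking for $W$ the span of the partial derivatives, we put
\[
\rho(F):=1-\delta_{b-1}(\nabla F)/2^{b-1}\in[0,1].
\]
Note that $\delta_{b-1}(\nabla F)$ is the degree of the gradient map. Both $s$ and $\rho$ are upper semicontinuous, and vanish for smooth cubics. We bound them in Sections \ref{subsec: arcs} and \ref{subsec: gradient}, and relate them to colengths in Section \ref{subsec: colength}.

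\subsection{Deformations of singular arcs}\label{subsec: arcs}

We use generic smoothness in the following form. If $I\to B$ is a morphism of varieties with $B$ irreducible, then over a dense open subset of $B$ the map on Zariski tangent spaces is surjective at \emph{every} point of $I$. To see this, stratify $I$ by smooth subvarieties.

Put $A_M=\bC[\zeta]/(\zeta^M)$. The next lemma is a form of Teissier's generic equisingularity condition \cite{Tei}.

\begin{lemma}\label{tangent}
Let $B$ be an irreducible subvariety of a finite-dimensional space of polynomials in $N$ variables, and let $f\in B$ be very general. If $\gamma\in A_M^N$ satisfies $f(\gamma)=0$ and $\nabla f(\gamma)=0$, then $v(\gamma)=0$ for all $v\in T_fB$.
\end{lemma}
\begin{proof}
For each $M$, apply generic smoothness to the variety of such pairs $(f,\gamma)$. The vector $v$ lifts to a tangent vector $(v,\dot\gamma)$. Differentiating $f(\gamma)=0$ gives $v(\gamma)=-\nabla f(\gamma)\cdot\dot\gamma=0$.
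\end{proof}

For a form $F$, the equation $F(\gamma)=0$ follows from $\nabla F(\gamma)=0$ by Euler's formula.

\begin{lemma}\label{dimension}
Let $Z\subset S_3$ be an irreducible subvariety of codimension at most $m$. Then a general $F\in Z$ has $s(F)\leq8+5\sqrt{m/b}$.
\end{lemma}
\begin{proof}
Take $F$ very general, and assume $s:=s(F)>8$. Let $C$ be a component of $\{\nabla F=0\}$ of dimension $s$, and let $\Lambda$ be its linear span, of dimension $e$.

We first bound the Hilbert function $h_C$. Choose general coordinates $y_1,\dots,y_s,w_1,\dots,w_{e-s}$ on $\Lambda$. A general zero-dimensional linear section of $\bP(C)$ spans the linear space cutting it out \cite[Proposition 18.10]{Har}. Hence $1,w_1,\dots,w_{e-s}$ are linearly independent over $\bC[y]$ as functions on $C$. It follows that
\[
h_C(2)\geq\binom{s+1}2+(e-s)s\geq\frac{es}2,\qquad
h_C(3)\geq\binom{s+2}3+(e-s)\binom{s+1}2\geq\frac{es^2}6 .
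\]
By Lemma \ref{tangent} with $M=1$, every cubic in $T_FZ$ vanishes on $C$. So if $e\geq b/4$, then $m\geq h_C(3)\geq bs^2/24$.

If $e<b/4$ we count parameters, by the method of \cite[Section 3]{Puk12}. Fix $\Lambda$, and take coordinates $(x,u)$ on $V$ with $\Lambda=\{u=0\}$. Write
\[
F\equiv F_0(x)+\sum_{i=1}^{b-e}u_iQ_i(x)\bmod(u)^2 .
\]
Then $C$ is a component of the common zero set of $\nabla F_0$ and the $Q_i$ in $\Lambda$. Start with a component of $\{\nabla F_0=0\}$ containing $C$. As long as it differs from $C$, cut it with some $Q_i$ that does not vanish on it, and keep a component containing $C$. This reaches $C$ in at most $e$ steps.

Thus $F_0$ and at most $e$ of the $Q_i$ leave finitely many possibilities for $C$. Each remaining $Q_i$ must vanish on $C$, and there are at least $b/2$ of them. Letting $\Lambda$ vary, we find that the cubics of this kind have codimension at least
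\[
\frac b2\cdot\frac{es}2-eb\geq\frac{ebs}8\geq\frac{bs^2}8 .
\]
As $F$ is very general in $Z$, we get $m\geq bs^2/8$. In both cases $s\leq5\sqrt{m/b}$.
\end{proof}

\subsection{The degree of the gradient map}\label{subsec: gradient}

We begin with some linear algebra. For subspaces $T,T'\subset V$, let $TT'\subset\Sym^2V$ be the span of the products of their elements. A basis of $V$ adapted to both subspaces shows that
\begin{equation}\label{intersection}
TV\cap T'V=(T\cap T')V+TT'.
\end{equation}

\begin{lemma}\label{linear}
Let $k,q$ be positive integers with $k+q(k+1)^2\leq b/4$. Let $\calN\subset\Sym^2V$ be a subspace with $\dim\calN<qb/2$, such that $\dim(\calN\cap uV)\leq b/4$ for all $u\in V$. Then $\calN\cap UV=0$ for a general $k$-dimensional subspace $U\subset V$.
\end{lemma}
\begin{proof}
Suppose not. We claim that, for a dense set of $U$, there is a subspace $T\supset U$ with
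\begin{equation}\label{large piece}
\dim T\leq k+1,\qquad\dim(\calN\cap TV)\geq b-k .
\end{equation}
Let $U=\langle v_1,\dots,v_k\rangle$, with $(v_i)$ in a small open subset of $V^k$ on which $\dim(\calN\cap UV)$ is constant. Choose a nowhere zero section $\nu=\sum v_iu_i\in\calN$, with the $u_i$ depending holomorphically on $(v_i)$.

Suppose that $u_i\notin U$ for some $i$ at some point, and put $T=U+\langle u_i\rangle$ there. The derivative of $\nu$ with respect to $v_i$ in a direction $w$ lies in $\calN\cap TV$, and equals $wu_i$ modulo $UV$. As $w$ varies, this gives \eqref{large piece}.

Otherwise $\nu=\sum a_{ij}v_iv_j$ throughout, with $(a_{ij})$ symmetric and holomorphic. Choose $i$ with $u:=\sum_ja_{ij}v_j\neq0$. The same derivative now lies in $\calN\cap UV$, and equals $2wu$ modulo $UU$. Thus \eqref{large piece} holds with $T=U$, and the claim is proved.

We now construct subspaces $0=T_0\subset T_1\subset\dots\subset T_q$ with $\dim T_i\leq i(k+1)$. Given $T_i$, choose $U$ as in the claim with $U\cap T_i=0$, and put $T_{i+1}=T_i+T$. We have $\dim(T\cap T_i)\leq1$, so \eqref{intersection} and the hypothesis give
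\[
\dim(\calN\cap TV\cap T_iV)\leq b/4+q(k+1)^2 .
\]
Therefore
\[
\dim(\calN\cap T_{i+1}V)-\dim(\calN\cap T_iV)\geq b-k-b/4-q(k+1)^2\geq b/2 .
\]
After $q$ steps we reach $\dim\calN\geq qb/2$, a contradiction.
\end{proof}

\begin{proposition}\label{polar}
Let $b$ be sufficiently large, and let $Z\subset S_3$ be an irreducible subvariety of codimension at most $m:=b^{9/8}$. Then a general $F\in Z$ has $\rho(F)\leq e^{-b^{2/5}/3}$.
\end{proposition}
\begin{proof}
Take $F$ very general. We enlarge the system of partial derivatives without changing $\delta_{b-1}$, and then degenerate it to a monomial system.

\smallskip
\noindent\textbf{Step 1: enlarging the system.}
Consider all $M$ and all $\gamma\in A_M^b$ with $\gamma(0)\neq0$ and $\nabla F(\gamma)=0$. Let $W\subset S_2$ be the space of quadrics vanishing on every such $\gamma$. It contains the partial derivatives of $F$. By the valuative criterion, the base ideals of the two systems on $\bP(V)$ have the same integral closure. On a common resolution they thus have the same fixed divisor. Since $\delta_{b-1}$ is the top self-intersection of the moving part,
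\[
\delta_{b-1}(W)=\delta_{b-1}(\nabla F).
\]

Finitely many $\gamma$ suffice to define $W$. Choose a linear form $\ell$ with $\ell(\gamma(0))\neq0$ for each of them. If $w\in S_2$ and $\ell w\in T_FZ$, then $w\in W$ by Lemma \ref{tangent}. Hence the annihilator $\calN\subset\Sym^2V$ of $W$ has dimension at most $m$.

\smallskip
\noindent\textbf{Step 2: applying Lemma \ref{linear}.}
For $u\neq0$ the derivative $\partial_u\colon S_3\to S_2$ is surjective. The cubics for which some $\partial_uF$ has corank greater than $b/4$ therefore have codimension at least $b^2/32-b>m$, and our $F$ is not among them. If $uv\in\calN$, then $v$ lies in the kernel of the quadric $\partial_uF$. Thus $\dim(\calN\cap uV)\leq b/4$.

Put $k=\lfloor b^{2/5}\rfloor$ and $q=\lfloor2m/b\rfloor+1$. Then $q(k+1)^2=O(b^{37/40})$, so Lemma \ref{linear} gives $\calN\cap UV=0$ for a general $U$ of dimension $k$. Dually, in general coordinates, the coefficients of the monomials $z_iz_j$ with $i\leq k$ can be prescribed arbitrarily in an element of $W$.

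\smallskip
\noindent\textbf{Step 3: the monomial system.}
Let $W_0$ be the lexicographic initial space of $W$ in general coordinates. By Step 2 it contains all $z_iz_j$ with $i\leq k$. If $z_iz_j\notin W_0$, then by strong stability at least $(b-i+1)(b-j+1)/2$ monomials are missing from $W_0$. So $z_iz_j\in W_0$ whenever $(b-i+1)(b-j+1)>2m$.

Put $I_1=\{1,\dots,k\}$ and $I_2=\{k+1,\dots,\lfloor b/2\rfloor\}$. Let $K_1\subset K_2$ consist of the last $\lceil4m/b\rceil$ and the last $\lceil\sqrt{2m}\rceil$ indices respectively. They are disjoint from $I_1\cup I_2$. We have shown that $W_0$ contains
\[
z_iz_j\ \ (i\in I_1,\ j\text{ arbitrary}),\qquad z_iz_j\ \ (i\in I_2,\ j\notin K_1),\qquad z_j^2\ \ (j\notin K_2).
\]

Let $\Delta=\{\alpha\in\mathbb R_{\geq0}^b:\sum\alpha_i=2\}$, and let $\Pi\subset\Delta$ be the convex hull of the exponents of the monomials in $W_0$. Write $\alpha(I)=\sum_{i\in I}\alpha_i$. A point $\alpha\in\Delta$ lies in $\Pi$ as soon as
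\[
\alpha(K_1)\leq\alpha(I_1)\quad\text{and}\quad\alpha(K_2)\leq\alpha(I_2).
\]
Indeed, monomials of the first kind pair the mass on $K_1$ with mass on $I_1$. Those of the second kind pair the mass on $K_2\setminus K_1$ with mass on $I_2$. The squares account for what is left.

\smallskip
\noindent\textbf{Step 4: the volume.}
A uniform point of $\Delta$ is obtained by normalising $b$ independent standard exponential random variables $\xi_i$. For disjoint $I$ and $K$, Markov's inequality gives
\[
\Pr\big(\xi(K)>\xi(I)\big)\leq\mathbb E\,e^{(\xi(K)-\xi(I))/2}=2^{|K|}(2/3)^{|I|}.
\]
We have $|K_1|=O(b^{1/8})$, $|K_2|=O(b^{9/16})$ and $\log(3/2)>1/3$. So for large $b$,
\[
1-\frac{\operatorname{vol}\Pi}{\operatorname{vol}\Delta}\leq2^{|K_1|}(2/3)^{|I_1|}+2^{|K_2|}(2/3)^{|I_2|}\leq e^{-b^{2/5}/3}.
\]
By Kouchnirenko's theorem \cite{Kou}, $b-1$ general members of $W_0$ have $2^{b-1}\operatorname{vol}\Pi/\operatorname{vol}\Delta$ simple common zeros in the torus of $\bP(V)$. These are not base points, and they persist under small deformations of $W_0$. Since $W_0$ is a limit of systems projectively equivalent to $W$, their number is at most $\delta_{b-1}(W)$.
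\end{proof}

\subsection{Proof of Theorem \ref{colength}}\label{subsec: colength}

\begin{proof}[Proof of Theorem \ref{colength}]
Write $s=s(F)$, $\rho=\rho(F)$ and $\delta_j=\delta_j(\nabla F)$. Since $J\subset\fm^2$, we have $L\geq2$. We claim that
\begin{equation}\label{basic}
\dim\calO/J\leq2^b\big(1-\rho+\rho(L/2)^s\big).
\end{equation}
Part (1) follows from this and Lemma \ref{dimension}. For part (2), Lemma \ref{dimension} and Proposition \ref{polar} show that, outside a closed subset of codimension greater than $b^{9/8}$,
\[
\rho L^s\leq\exp\big(-b^{2/5}/3+O(b^{1/16}\log b)\big)\leq e^{-b^{1/3}}.
\]

To prove \eqref{basic} we use the mixed multiplicities of $J$ and $\fm$ \cite{Tei}. Fix generators of $J$. Let $e_j$ be the colength of $j$ general linear combinations of them on a general $j$-dimensional subspace of $V$, with $e_0=1$. Then $\dim\calO/J\leq e_b$. For $j\leq b-s$ the quadratic parts of the combinations form a regular sequence on the subspace, so $e_j=2^j$.

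For $j<b$, consider the curve cut out by $j$ general combinations on a general $(j+1)$-dimensional subspace. Let its branches have multiplicities $m_i$ and primitive parametrisations $\gamma_i$. Intersecting with a general hyperplane, or with one more combination, gives
\[
e_j=\sum m_i\ord\gamma_i,\qquad e_{j+1}=\sum m_i\ord J(\gamma_i).
\]
Apply the implicit function theorem on the blow-up of the origin. Each of the $\delta_j$ transverse intersection points of the quadratic parts gives a reduced smooth branch, along which $J$ has order $2$. On the other branches we use the bound on the exponent, and obtain
\[
e_{j+1}\leq2\delta_j+L(e_j-\delta_j).
\]
From $\delta_{j+1}\leq2\delta_j$ we get $\delta_j\geq(1-\rho)2^j$. Hence the numbers $\eta_j=e_j/2^j-1+\rho$ satisfy $\eta_{j+1}\leq(L/2)\eta_j$. As $\eta_{b-s}=\rho$, this proves \eqref{basic}.
\end{proof}

\section{Proof of the main theorems}\label{sec: main}

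We will deduce Theorems \ref{main} and \ref{main2} from one local statement.

\begin{theorem}\label{local}
Fix $\varepsilon>0$, let $a$ be sufficiently large in terms of $\varepsilon$, and put $\kappa=\kappa(a)$. Suppose that $d\geq4$, or that $d=3$ and $N>\kappa$. Call $f\in\calP_{N,d}$ \emph{exceptional} if $J_f$ has exponent at most $a+2$ and one of the following statements fails:
\begin{enumerate}
\item $\mu(f)\leq(1+\varepsilon)2^\kappa$ and $\tau(f)\leq(1+\varepsilon)\sigma(\kappa)$;
\item if $f$ has corank at most $0.9\kappa$, then $\mu(f)\leq2^\kappa/\kappa^3$.
\end{enumerate}
Then the closure of the set of exceptional polynomials has codimension greater than $a$.
\end{theorem}

We estimate Tjurina numbers in Section \ref{subsec: Tjurina} and prove Theorem \ref{local} in Section \ref{subsec: local}. The condition on the exponent is verified for hyperplane sections in Section \ref{subsec: sections}.

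\subsection{Tjurina numbers}\label{subsec: Tjurina}

Let $E$ be the space of the tuples $\xi=(F,Q_1,\dots,Q_p,R)$ in \eqref{normal form}. Thus $E=S_3\oplus S_2^{\oplus p}\oplus S_4$ if $d\geq4$. If $d=3$, then $R=0$ and $E=S_3\oplus S_2^{\oplus p}$, and we assume $p\geq1$. With $G$ as in \eqref{residual}, put
\[
\lambda(\xi)=\dim\bC[z]\big/\big((\nabla F,G)+\fm^{b^3}\big).
\]
This function is upper semicontinuous and $\GL(V)$-invariant. If $J_g$ has exponent at most $b^2$, then $\fm^{b^3}\subset J_g$. Moreover $\sum z_i\partial_ig-3g\equiv G\bmod\fm^5$. Passing to initial forms, we get
\begin{equation}\label{tau lambda}
\tau(g)\leq\lambda(\xi).
\end{equation}

\begin{proposition}\label{Tjurina}
Fix $\varepsilon>0$. For $b$ sufficiently large, independently of $p$, the closed subset $\{\lambda>(1+\varepsilon)\sigma(b)\}$ of $E$ has codimension greater than $m:=b^{1.01}$.
\end{proposition}
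\begin{proof}
Suppose that it has a component $Z$ of codimension at most $m$. Then $Z$ is $\GL(V)$-invariant. Put $t=\lceil b^{0.9}\rceil$, so that $m\leq t^{9/8}$ and $b^3\leq t^4$.

We first show that restriction of forms to a general subspace $V'\subset V$ of codimension $t$ is dominant on $Z$. Write $E^*=\bigoplus_{j=2}^4\Sym^jV\otimes U_j$, and let $\calN\subset E^*$ be the conormal space at a smooth point of $Z$. If restriction is not submersive there, then $\calN$ contains a nonzero element of $\bigoplus_j\Sym^jV'\otimes U_j$.

Suppose this happens for general $V'$. Contracting $\calN$ with a general element of $U_j^*$, for a suitable $j$, gives a subspace of $\Sym^jV$ of dimension at most $m$ that meets $\Sym^jV'$ nontrivially for general $V'$. Its annihilator $W\subset S_j$ then does not restrict onto the forms on $V'$. So the reverse lexicographic generic initial space of $W$ misses a monomial in $z_1,\dots,z_{b-t}$. By strong stability it misses every monomial of degree $j$ in the last $t+1$ variables. This gives $\binom{t+2}2\leq m$, which is false.

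Choose coordinates $x_1,\dots,x_{b-t},y_1,\dots,y_t$ with $V'=\{y=0\}$. Scaling $y$ to zero shows that $Z$ contains the restriction of each of its points. By dominance, $Z$ contains every tuple that involves only $x$.

Fix forms $Q_i(x)$ and $R(x)$ with $G=(\sum x_i)^4$. When $d=3$ we do this by taking for $Q_1$ a multiple of $(\sum x_i)^2$. Consider the affine space of tuples
\[
\xi_H=\Big(\sum x_i^3+H(y),\,Q_1,\dots,Q_p,\,R\Big),
\]
where $H$ is a cubic form in $y$. It meets $Z$ at $H=0$, so its intersection with $Z$ has codimension at most $m\leq t^{9/8}$ in it. Hence there is a $\xi_H\in Z$ such that Theorem \ref{colength}(2), in $t$ variables, applies to the ideal $(\nabla H)+(y)^{b^3}$. Together with \eqref{Lefschetz}, this gives
\[
\lambda(\xi_H)\leq\sigma(b-t)\cdot\big(1+e^{-t^{1/3}}\big)2^t .
\]
Since $t=o(b)$, the right-hand side is $(1+o(1))\sigma(b)$. This contradicts the choice of $Z$.
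\end{proof}

\subsection{Proof of Theorem \ref{local}}\label{subsec: local}

\begin{proof}[Proof of Theorem \ref{local}]
The polynomials of corank greater than $\kappa$ have codimension greater than $a$, and those of corank $0$ are not exceptional. Fix a corank $b$ with $1\leq b\leq\kappa$, and put
\[
r=\kappa-b,\qquad m=a-\binom{b+1}2<(r+1)(\kappa+1).
\]
Quadratic forms of corank $b$ form one $\GL(N)$-orbit, of codimension $\binom{b+1}2$, and being exceptional is a $\GL(N)$-invariant property. It therefore suffices to work in the affine space of polynomials with quadratic part $\sum_{i=1}^{N-b}u_i^2$, and to show that the exceptional ones lie in a closed subset of codimension greater than $m$. By \eqref{normal form}, this space maps linearly onto $E$ and onto $S_3$.

\smallskip
\noindent\textbf{Case 1: $r\leq(\log\kappa)^3$.}
Here $m\leq b^{1.01}$ and $a+2\leq b^2$. Theorem \ref{colength}(2), Proposition \ref{Tjurina} and \eqref{tau lambda} give (1) outside a closed subset of codimension greater than $m$. Statement (2) is vacuous.

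\smallskip
\noindent\textbf{Case 2: $r>(\log\kappa)^3$.}
By Theorem \ref{colength}(1), outside a closed subset of codimension greater than $m$ we have
\[
\log_2\mu(f)\leq\kappa-r+s\log_2(a+2),\qquad s=\min\{b,\,8+5\sqrt{m/b}\}.
\]
If $b\geq\kappa/2$, then $s=O(\sqrt r)$. If $b<\kappa/2$, then $r>\kappa/2$ and $s=O(a^{1/3})=O(\kappa^{2/3})$. Either way, $s\log_2(a+2)\leq r/2$ for large $a$. Thus $\tau(f)\leq\mu(f)\leq2^{\kappa-r/2}\leq2^\kappa/\kappa^3$, which gives both (1) and (2).
\end{proof}

\subsection{Deformations of hyperplane sections}\label{subsec: sections}

In low degree, the jets of a hyperplane section are far from arbitrary. We get around this by adapting to arcs the argument of \cite[Lemma 3.8]{LSV}. Similar arguments for projections appear in \cite{Mat,BE}.

\begin{proposition}\label{sections}
Let $X\subset\bP^{n+1}$ be a very general hypersurface of degree $d\geq3$, and let $Y$ be any hyperplane section of $X$.
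\begin{enumerate}
\item $Y$ has at most $n+1$ singular points, and at each of them the Jacobian ideal has exponent at most $n+1$.
\item The coranks $b_1,b_2$ of two distinct singular points of $Y$ satisfy $\binom{b_1}2+\binom{b_2}2<n$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $A$ be one of the algebras $A_M$ or $\bC^M$. Consider the variety of quadruples $(\Phi,h,\gamma,u)$, where $\Phi$ is a form of degree $d$, $h$ is a nonzero linear form, $\gamma\in A^{n+2}$ and $u\in A$, subject to
\[
\Phi(\gamma)=0,\qquad h(\gamma)=0,\qquad\nabla\Phi(\gamma)=u\nabla h .
\]
Take such a quadruple in which $\Phi$ is the equation of $X$. By generic smoothness, every form $\Psi$ of degree $d$ lifts to a tangent vector $(\Psi,\dot h,\dot\gamma,\dot u)$. Differentiating the first two equations gives $\Psi(\gamma)+uh(\dot\gamma)=0$ and $\dot h(\gamma)+h(\dot\gamma)=0$. Hence
\[
\Psi(\gamma)=u\dot h(\gamma).
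\]

Let $D_j\subset A$ be the space of values at $\gamma$ of the forms of degree $j$. We have shown that $\dim D_d\leq\dim D_1$. Assume that some linear form takes the value $1$ at $\gamma$. Then $D_1\subset D_2\subset D_d$, so $D_1=D_2$ is a subalgebra of $A$. It has dimension at most $n+1$, because $h(\gamma)=0$.

First let $A=\bC^M$, and let $\gamma$ be given by $M$ distinct singular points of $Y$ in an affine chart. Then $D_1$ separates these points, so $D_1=A$ and $M\leq n+1$.

Next let $f=\Phi(1,x_1,\dots,x_n,0)$ be the equation of $Y$ at a singular point, placed at the origin. Take a nonconstant arc $\gamma$ through the origin with $\ord J_f(\gamma)\geq M$. By the chain rule and Euler's formula, $(1,\gamma,0)$ defines a quadruple as above with $A=A_M$ and $h=x_{n+1}$. The algebra $D_1$ contains all powers of a coordinate of $\gamma$ of least order. Therefore $M/\ord\gamma\leq n+1$.

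(2) Fix a hyperplane with coordinates $x_0,\dots,x_n$, and let the two points be the first two coordinate points. They are singular on $Y$ if and only if the coefficients of the $2(n+1)$ distinct monomials $x_0^{d-1}x_i$ and $x_1^{d-1}x_i$ vanish. The coefficients of $x_0^{d-2}x_ix_j$ and of $x_1^{d-2}x_ix_j$, for $i,j\geq2$, define two independent quadratic forms. These must have coranks at least $b_1-1$ and $b_2-1$. The hyperplane and the two points depend on $3n+1$ parameters, so
\[
2(n+1)+\binom{b_1}2+\binom{b_2}2\leq3n+1 .\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{main2}}

\begin{proof}[Proof of Theorem \ref{main}]
The lower bounds are given by Proposition \ref{lower}. For the upper bounds, apply Theorem \ref{local} with $N=a=n$.

Fix a point and a hyperplane through it. The forms of degree $d$ whose section is singular at the point have codimension $n+1$, and taking the affine equation of the section maps them linearly onto $\calP_{n,d}$. Those with an exceptional section therefore lie in a closed subset of codimension greater than $2n+1$ in the space of all forms. Being exceptional depends only on the hypersurface germ, and the point and hyperplane depend on $2n+1$ parameters. Hence no hyperplane section of a general $X$ has an exceptional singular point.

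Now let $X$ be very general, and let $Y$ be a hyperplane section. By Proposition \ref{sections}(1), both statements in Theorem \ref{local} hold at every singular point of $Y$. Since $n\sim\kappa^2/2$, Proposition \ref{sections}(2) shows that at most one of these points has corank greater than $0.9\kappa$. The others contribute at most
\[
(n+1)2^\kappa/\kappa^3=O(2^\kappa/\kappa)=o(\sigma(\kappa))
\]
to $\mu(Y)$ and to $\tau(Y)$. For large $n$ we conclude that $\mu(Y)\leq(1+2\varepsilon)2^\kappa$ and $\tau(Y)\leq(1+2\varepsilon)\sigma(\kappa)$. None of the estimates depends on $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By semicontinuity we may take $f\in B$ very general. Let $\gamma$ be a nonconstant arc through the origin with $\ord J_f(\gamma)\geq M$, and let $x$ be a coordinate of least order along $\gamma$. The span of $x^2,\dots,x^{a+2}$ has dimension $a+1$, so it contains a nonzero $v\in T_fB$. Lemma \ref{tangent} gives
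\[
M\leq\ord v(\gamma)\leq(a+2)\ord\gamma .
\]
Thus $J_f$ has exponent at most $a+2$. By Theorem \ref{local}, $f$ is not exceptional, which proves the upper bounds. For the last assertion, let $B$ be the locus of corank at least $\kappa(a)$ and apply Proposition \ref{lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{modality}]
For $d$ large, let $c$ be the codimension at $f$ of the $\mu$-constant stratum in $\calP_{N,d}$. By Gabrielov's theorem, the right modality of $f$ equals $\mu-1-c$ (see \cite{Gab} and \cite[Chapter 15]{AGV}). Apply Theorem \ref{main2}, with $\varepsilon=1/2$ and $a=\max\{c,a_0\}$, to a component of the stratum of codimension $c$. We get $\mu<2^{\kappa(a)+1}$. If $\mu$ is large, this forces $a=c$ and $\kappa(c)\geq k$. Hence $c\geq\binom{k+1}2$.

For $x_1^3+\dots+x_k^3$ we have $\mu=2^k$. The stratum contains all polynomials with zero quadratic part and smooth cubic part, so $c\leq\binom{k+1}2$, and equality holds.
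\end{proof}

\end{document}
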